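\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{ppn}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{assumption}{Assumption}
\newtheorem{example}{Example}
\newtheorem{remark}[thm]{Remark}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\bE}{\mathbf E}
\newcommand{\bP}{\mathbf P}
\newcommand{\g}{\mathfrak g}
\newcommand{\cN}{\mathcal N}
\newcommand{\cH}{\mathcal H}
\newcommand{\cF}{\mathcal F}
\newcommand{\cE}{\mathcal E}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\one}{\mathbf 1}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Leb}{Leb}
\DeclareMathOperator{\sech}{sech}
\allowdisplaybreaks

\title[Ferromagnetic Ising Models on Arbitrary Graphs]{Ferromagnetic Ising Models on Arbitrary Graphs: Local Asymptotic Normality and Efficient Inference at Almost All Temperatures}
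\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the classical theory of maximum likelihood holds for a single sample from a ferromagnetic Ising model on an arbitrary weighted graph, outside a set of inverse temperatures whose Lebesgue measure tends to zero. Off this set the Hamiltonian satisfies a central limit theorem, the model is locally asymptotically normal, the maximum likelihood estimate is asymptotically normal and locally asymptotically minimax, and Wald intervals and likelihood ratio tests are valid. We assume only a moment bound on the row sums of the interaction matrix and that the log-partition function has a fixed, diverging order of growth. No mixing, symmetry, randomness or convergence of the graphs is required. In particular, the results cover all bounded degree graphs, at high and at low temperature. The exceptional set cannot be removed, and the corresponding statement for the three-state Potts model is false. The proof rests on two estimates that are uniform over all ferromagnets: a modulus of continuity for the energy carried by any set of edges, and a strict improvement of a bound of Aizenman, Barsky and Fern\'andez on the temperature derivative of the magnetization.
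\end{abstract}

\maketitle

\section{Introduction}

The Ising model is the standard description of binary data whose dependence is carried by a network. Let $J_N$ be a symmetric $N\times N$ matrix with nonnegative entries and zero diagonal. The ferromagnetic Ising model with interaction matrix $J_N$ and inverse temperature $\beta\ge 0$ is the law on $\{-1,1\}^N$ given by
\begin{equation}\label{eq:model}
\P_\beta(\sigma)=2^{-N}e^{\beta H_N(\sigma)-\psi_N(\beta)},\qquad H_N(\sigma)=\sum_{i<j}J_N(i,j)\sigma_i\sigma_j .
\end{equation}
We call $H_N$ the Hamiltonian and $\psi_N$ the log-partition function. The Fisher information and the standardized score are
\[
I_N(\beta)=\psi_N''(\beta)=\Var_\beta(H_N),\qquad \Delta_N(\beta)=\frac{H_N-\psi_N'(\beta)}{\sqrt{I_N(\beta)}} .
\]

The statistical problem is to infer $\beta$ from one sample $\sigma$, with $J_N$ known. Rates of estimation are understood for general networks, through the work of Chatterjee \cite{Cha} and of Bhattacharya and Mukherjee \cite{BM} on pseudolikelihood. The limit law of the maximum likelihood (ML) estimate, and the best attainable constant, have been found only for particular geometries. These include lattices \cite{Mase,Jan}, the complete graph \cite{CG}, dense regular graphs \cite{XM}, and, in recent work of Mukherjee, Bhowal, Chatterjee and Bhattacharya \cite{MBCB}, subcritical inhomogeneous random graphs of average degree at least of order $N^{1/3}$. The last paper asks whether Ising models admit an optimality theory like the one for independent samples.

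Each of these results starts from a mixing estimate or from an asymptotic formula for $\psi_N$. Neither is available for a general network, which may have communities and bottlenecks at many scales and may undergo any number of phase transitions. We show that neither is needed, if a vanishing set of temperatures is set aside. The simplest case of our main theorem reads as follows. Let $\mathcal G(d,k)$ be the set of all graphs with maximum degree at most $d$ and at least $k$ edges, and let $J_N$ be the adjacency matrix. Then, for every $d$ and every $B<\infty$,
\begin{equation}\label{eq:headline}
\lim_{k\to\infty}\ \sup_{G\in\mathcal G(d,k)}\ \int_0^B \sup_{x\in\mathbb R}\big|\P_\beta(\Delta_N(\beta)\le x)-\Phi(x)\big|\,d\beta=0,
\end{equation}
where $\Phi$ is the standard normal distribution function.

\subsection{Summary of Results}
The first three items hold under Assumption \ref{ass} below, for $\beta$ outside a set $\cE_N$ with $\Leb(\cE_N)\to0$.

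\begin{itemize}
\item \textit{Efficient Estimation}: The ML estimate is asymptotically normal with variance $1/I_N(\beta)$, and the plug-in confidence interval has the nominal coverage (Theorem \ref{thm:mle}). The estimate is locally asymptotically minimax, with the sharp constant (Theorem \ref{thm:minimax}).

\item \textit{Limit of Experiments}: The local experiments converge to a Gaussian shift, and Wilks' theorem holds (Theorem \ref{thm:lan}).

\item \textit{Fluctuations of the Hamiltonian}: The score $\Delta_N(\beta)$ converges to $\cN(0,1)$, together with its moment generating function (Theorem \ref{thm:clt}). This is the main theorem, and the two items above follow from it.

\item \textit{Sharpness}: The sets $\cE_N$ cannot be replaced by a fixed null set. Moreover, the main theorem fails for the three-state Potts model (Proposition \ref{ppn:sharp}). It is therefore not a consequence of convexity or of the exponential family structure.

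\item \textit{Uniform Estimates for Ferromagnets}: The energy of any set of edges, in any ferromagnet, has a universal modulus of continuity in the temperature (Theorem \ref{thm:heat}). In a field $h$, the logarithmic temperature derivative of the magnetization is $o(1/h)$, uniformly over graphs with bounded row sums (Theorem \ref{thm:response}).
\end{itemize}

Our method does not locate $\cE_N$, and we obtain no rate for its measure. Thus it does not replace results such as those of \cite{MBCB,XM}, which give an explicit variance at every temperature in their range.

\subsection{Related Work}
On $\mathbb Z^d$, central limit theorems away from the critical point follow from Newman's theorem \cite{New} and the decay of truncated correlations \cite{ABF,DGR,GPPS}. For the model of \cite{MBCB}, further high temperature limit theorems appear in \cite{BCM,BhM}. On random graphs of bounded average degree, \cite{CKRZZ} treats the fluctuations of the free energy and \cite{PS} the critical magnetization. Deb \cite{Deb} proves central limit theorems for the pseudolikelihood estimate under weak conditions on $J_N$. That argument uses the conditional centering of the pseudolikelihood score, which the likelihood score lacks. The difficulty of a central limit theorem for $H_N$ without structural conditions on $J_N$ is noted in \cite{LMG}.

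Continuity of the energy in $\beta$ is known on $\mathbb Z^d$ \cite{Bod,ADS}, on amenable transitive graphs \cite{Rao}, and for the plus state on nonamenable unimodular transitive graphs \cite{Hut}. Theorem \ref{thm:heat} is a finite volume statement of this kind that needs no symmetry. Its proof applies the classical combination of the Lee--Yang and Vitali theorems \cite{LY,LP} after a rescaling. The rest of the paper uses Aizenman's random currents \cite{Aiz}. The role of cut edges of the double current in the study of the energy goes back to \cite{ADS,Rao,Hut}, and a related two-replica formula for edge counts is used in \cite{FGZ}. The path exploration in Appendix \ref{app:response} is a version of the random walk representations in \cite{Aiz,BFS}.

\subsection{Asymptotic Notation}
We write $x_N\lesssim y_N$ if $x_N\le Cy_N$ for a constant $C$ and all large $N$, and $x_N\asymp y_N$ if also $y_N\lesssim x_N$. Constants $c,C>0$ may change between lines. For vectors, $\|\cdot\|$ is the Euclidean norm.

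\section{Estimation, Confidence Intervals, and Minimaxity}\label{sec:est}

\subsection{Preliminaries}
Let $r_i=\sum_jJ_N(i,j)$ denote the row sums.

\begin{assumption}\label{ass}
There are an open interval $\Theta\subseteq(0,\infty)$ and a sequence $a_N\to\infty$ such that:
\begin{enumerate}
\item $\psi_N(\beta)\asymp a_N$ for each $\beta\in\Theta$;
\item $\sum_i r_i^2\,\one\{r_i>r\}\lesssim a_N$ for some constant $r>0$.
\end{enumerate}
\end{assumption}

Condition (1) is the growth condition under which \cite{BM} obtains the rate $\sqrt{a_N}$. Divergence of $a_N$ is necessary, since consistent estimation is impossible when $\psi_N$ stays bounded \cite[Theorem 2.3]{BM}. Condition (2) is a normalization, and is automatic for bounded row sums. Two lower bounds help in checking (1). Expanding the exponential gives $\psi_N(\beta)\ge\sum_{i<j}\log\cosh(\beta J_N(i,j))$. The Gibbs variational principle gives, for $g\in[-1,1]^N$,
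\begin{equation}\label{eq:var}
\psi_N(\beta)\ge\frac\beta2\,g^\top J_Ng-\sum_i\mathcal I(g_i),\qquad \mathcal I(x)=\tfrac{1+x}2\log(1+x)+\tfrac{1-x}2\log(1-x).
\end{equation}

\begin{example}[Bounded degree graphs]\label{ex:bounded}
If $J_N$ is the adjacency matrix of any graph of bounded degree, Assumption \ref{ass} holds with $\Theta=(0,\infty)$ and $a_N$ the number of edges, provided this diverges.
\end{example}

\begin{example}[Chatterjee's conditions]
If $\|J_N\|_{\rm op}\lesssim1$ and $\psi_N(\beta_0)\gtrsim N$, as in \cite{Cha}, it holds with $\Theta=(\beta_0,\infty)$ and $a_N=N$.
\end{example}

\begin{example}[Regular graphs]
Let $J_N$ be the adjacency matrix of any $d_N$-regular graph, divided by $d_N$. By \eqref{eq:var}, the assumption holds on $(1,\infty)$ with $a_N=N$. If $d_N=o(N)$, it also holds on $(0,1)$ with $a_N=N/d_N$, by \cite[Lemma 7.1]{BM}. No expansion is required.
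\end{example}

\subsection{Asymptotic Distribution of the Maximum Likelihood Estimate}
Let $\hat\beta_N\in[0,\infty]$ maximize the strictly concave function $\ell_N(\beta)=\beta H_N(\sigma)-\psi_N(\beta)$. Theorem \ref{thm:clt} below provides deterministic sets $\cE_N\subset\Theta$ with
\[
\Leb(\cE_N)\to0,
\]
and these sets are used throughout the paper. We call a sequence $\beta_N$ \emph{regular} if it stays in a compact subset of $\Theta$ and $\beta_N\notin\cE_N$. Convergence along all regular sequences is the same as uniform convergence on $\Theta_0\setminus\cE_N$ for every compact $\Theta_0\subset\Theta$.

\begin{thm}\label{thm:mle}
Under Assumption \ref{ass}, for every regular sequence $\beta_N$ and under $\P_{\beta_N}$,
\[
\sqrt{I_N(\beta_N)}\,(\hat\beta_N-\beta_N)\xrightarrow{D}\cN(0,1)\qquad\text{and}\qquad \frac{I_N(\hat\beta_N)}{I_N(\beta_N)}\xrightarrow{P}1 .
\]
\end{thm}

The proofs for this section and the next are in Appendix \ref{app:stat}. Let $z_{\alpha/2}=\Phi^{-1}(1-\alpha/2)$, and let $\mathcal C_N$ be the interval with endpoints $\hat\beta_N\pm z_{\alpha/2}I_N(\hat\beta_N)^{-1/2}$. By Theorem \ref{thm:mle}, its coverage tends to $1-\alpha$ along regular sequences. Consequently, for every compact $\Theta_0\subset\Theta$,
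\[
\int_{\Theta_0}\big|\P_\beta(\beta\in\mathcal C_N)-(1-\alpha)\big|\,d\beta\to0 .
\]
To form this interval one need not know $a_N$ or the phase of the model.

\begin{remark}[Computation]
The proof shows that any estimate which maximizes $\ell_N$ up to $o_P(1)$ has the same limit. For ferromagnets, the algorithm of Jerrum and Sinclair \cite{JS} approximates $\psi_N(\beta)$ within $\varepsilon$, with high probability, in time polynomial in $N$ and $1/\varepsilon$. Maximizing the approximate likelihood over a polynomially fine grid therefore gives an efficient estimate in polynomial time.
\end{remark}

\subsection{Local Asymptotic Minimax Estimation}
For a regular sequence $\beta_N$, put $\beta_{N,t}=\beta_N+t/\sqrt{I_N(\beta_N)}$. Let $\mathcal L\ge0$ be an even continuous loss function that is nondecreasing on $[0,\infty)$. For an estimate $\bar\beta_N$ and a finite set $T\subset\mathbb R$, define
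\[
\mathcal R_N(\bar\beta_N,T)=\max_{t\in T}\ \E_{\beta_{N,t}}\mathcal L\Big(\sqrt{I_N(\beta_N)}\,(\bar\beta_N-\beta_{N,t})\Big).
\]

\begin{thm}\label{thm:minimax}
Under Assumption \ref{ass}, for every regular sequence and all estimates $\bar\beta_N$,
\[
\sup_T\ \liminf_{N\to\infty}\mathcal R_N(\bar\beta_N,T)\ge\int\mathcal L\,d\Phi .
\]
If $\mathcal L$ is bounded, then $\mathcal R_N(\hat\beta_N,T)\to\int\mathcal L\,d\Phi$ for every $T$. The same holds for $\mathcal L(x)=x^2$, provided that $I_N(\beta_N)\lesssim a_N$ and that $\hat\beta_N$ is projected onto a compact interval $\Theta_1\subset\Theta$ whose interior contains the limit points of $\beta_N$.
\end{thm}

Since $\int_{\Theta_1}I_N(\beta)\,d\beta\lesssim a_N$, the extra condition for squared loss excludes a set of arbitrarily small measure.

\section{Limit of Experiments and Goodness-of-Fit Testing}\label{sec:lan}

\begin{thm}\label{thm:lan}
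Under Assumption \ref{ass}, the following hold for every regular sequence $\beta_N$ and every $t\in\mathbb R$.
\begin{enumerate}
\item (Local asymptotic normality) With a nonrandom error term,
\[
\log\frac{d\P_{\beta_{N,t}}}{d\P_{\beta_N}}=t\Delta_N(\beta_N)-\frac{t^2}2+o(1),
\]
and $\Delta_N(\beta_N)\xrightarrow{D}\cN(t,1)$ under $\P_{\beta_{N,t}}$. Hence the experiments $\{\P_{\beta_{N,t}}\}_t$ converge to $\{\cN(t,1)\}_t$.
\item (Likelihood ratio test) The test that rejects $\beta=\beta_N$ when $2(\ell_N(\hat\beta_N)-\ell_N(\beta_N))>z_{\alpha/2}^2$ has asymptotic level $\alpha$. Its power at $\beta_{N,t}$ tends to $\Phi(-z_{\alpha/2}-t)+\Phi(-z_{\alpha/2}+t)$.
\end{enumerate}
\end{thm}

Some exceptional set is unavoidable, because the limit experiment at a mean-field critical point is not Gaussian \cite{XM}. The next result shows that the set must be allowed to move with $N$, and that the result is specific to the Ising interaction.

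\begin{ppn}\label{ppn:sharp}
\leavevmode
\begin{enumerate}
\item There are Ising models satisfying Assumption \ref{ass}, with $\Theta=(0,\infty)$ and $a_N=N$, such that $\Delta_N(\beta)$ does not converge to $\cN(0,1)$ for any fixed $\beta\in[1,2]$.
\item Let $\sigma_i\in\{1,2,3\}$, and replace $\sigma_i\sigma_j$ by $\one\{\sigma_i=\sigma_j\}$ and $2^{-N}$ by $3^{-N}$ in \eqref{eq:model}. There are nonnegative matrices with bounded row sums and $\psi_N\asymp N$ for which the conclusion of Theorem \ref{thm:clt} is false.
\end{enumerate}
\end{ppn}

\section{Fluctuations of the Hamiltonian}\label{sec:ham}

\subsection{The Central Limit Theorem}

\begin{thm}[Fluctuations of the Hamiltonian]\label{thm:clt}
Under Assumption \ref{ass}, there are Borel sets $\cE_N\subset\Theta$ with $\Leb(\cE_N)\to0$ and the following property. If $\beta_N\notin\cE_N$ stays in a compact subset of $\Theta$, then
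\[
\E_{\beta_N}e^{t\Delta_N(\beta_N)}\to e^{t^2/2}\qquad\text{for all }t\in\mathbb R .
\]
In particular, $\Delta_N(\beta_N)\xrightarrow{D}\cN(0,1)$.
\end{thm}

Applied to an arbitrary sequence of graphs as in Example \ref{ex:bounded}, this gives \eqref{eq:headline}. The proof is in Appendix \ref{app:clt}. It uses the two theorems stated next.

\subsection{Uniform Estimates for Ferromagnets}
A \emph{ferromagnet} $(K,h)$ on a finite set $V$ consists of couplings $K_{xy}=K_{yx}\ge0$, with $K_{xx}=0$, and fields $h_x\ge0$. Put
\[
\cH=\sum_{\{x,y\}}K_{xy}\sigma_x\sigma_y,\qquad Z(K,h)=2^{-|V|}\sum_\sigma e^{\cH+\sum_xh_x\sigma_x},\qquad |K|=\sum_{\{x,y\}}K_{xy}.
\]
Write $\av\cdot=\av\cdot_{K,h}$ for the Gibbs expectation, $m_x=\av{\sigma_x}$, and $\rho_x=1+\sum_yK_{xy}$.

\begin{thm}[No latent heat]\label{thm:heat}
There is a universal function $\omega$ on $(0,1]$, with $\omega(\lambda)\to0$ as $\lambda\to0$, for which the following holds. Let $(K,h)$ be a ferromagnet, let $0\le K'\le K$ entrywise, and let $\cH'=\sum_{\{x,y\}}K'_{xy}\sigma_x\sigma_y$. Then, for all $\lambda\in(0,1]$,
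\begin{align}
\av{\cH'}_{K+\lambda K',h}-\av{\cH'}_{K-\lambda K',h}&\le\omega(\lambda)|K'|,\label{eq:heat}\\
\big\langle|\cH'-\av{\cH'}|\big\rangle&\le\omega(\lambda)|K'|+1/\lambda.\label{eq:conc}
\end{align}
\end{thm}

The proof is in Appendix \ref{app:heat}. Taking $K'=K$ shows that every limit of $\psi_N/|J_N|$, along any sequence of graphs, is continuously differentiable on $(0,\infty)$. For amenable transitive graphs this is a result of Raoufi \cite{Rao}. We will need the freedom to choose $K'$ much smaller than $K$.

\begin{thm}[Response of the magnetization]\label{thm:response}
For every $\eta\in(0,1)$ there is $\delta_0(\eta)\in(0,1)$ with the following property. Let $0<\delta\le\delta_0(\eta)$, and let $(K,h)$ be a ferromagnet with positive fields such that
\begin{equation}\label{eq:field}
h_x\ge\delta\rho_x\max\big\{\eta\,(Km)_x,\ \min(m_x,\eta)\big\}\qquad\text{for all }x\in V.
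\end{equation}
Then $\Cov(\sigma_a,\cH)\le5m_a/\delta$ for every $a\in V$.
\end{thm}

The proof is in Appendix \ref{app:response}. To interpret the statement, let $K=\beta J$ have row sums at most $R$, and let the field be a constant $h$. The Aizenman--Barsky--Fern\'andez inequality \cite{ABF} and concavity in the field give $\beta\,\partial_\beta\log m_a\le R/h$. Taking $\delta=h/(\eta(1+R)^2)$ in Theorem \ref{thm:response} gives instead
\[
\beta\,\partial_\beta\log m_a=o(1/h)\qquad\text{as }h\to0,
\]
uniformly in the graph, the vertex and the temperature.

This gain is what Theorem \ref{thm:clt} requires. Suppose for simplicity that $a_N=N$. At most temperatures, a field $h=o(N^{-1/2})$ does not change the fluctuations of the Hamiltonian. In the double random current, those fluctuations are carried by signs attached to classes of edges that lie in series. A Gaussian limit follows at most temperatures if these classes have size $o(\sqrt N)$. The classical bound limits their size to $O(1/h)$, which just fails to suffice. Theorem \ref{thm:response} improves this to $o(1/h)$.

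\appendix

\section{Proof of Theorem \ref{thm:heat}}\label{app:heat}

We use three classical facts about ferromagnets \cite[Chapter 3]{FV}. Write $\sigma_S=\prod_{x\in S}\sigma_x$.
\begin{itemize}
\item \emph{Griffiths' inequalities}: $\av{\sigma_S}\ge0$ and $\Cov(\sigma_S,\sigma_{S'})\ge0$. Hence $\av{\sigma_S}$ is nondecreasing in every coupling and every field.
\item \emph{The FKG inequality}: increasing functions of $\sigma$ are nonnegatively correlated.
\item \emph{The Lee--Yang theorem}: $Z(K,h)\ne0$ for complex $h$ with $\operatorname{Re}h_x>0$ for all $x$.
\end{itemize}
For such complex fields we also have
\begin{equation}\label{eq:herglotz}
\operatorname{Re}\av{\sigma_x}>0 .
\end{equation}
Indeed, split $Z=Z_++Z_-$ according to the value of $\sigma_x$. The Lee--Yang theorem on $V\setminus\{x\}$ gives $Z_+\ne0$. Adding to $h_x$ a number with nonnegative real part gives $Z_++uZ_-\neq0$ for $0<|u|\le1$. Thus $|Z_-|<|Z_+|$, which is \eqref{eq:herglotz}.

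\subsubsection*{Step 1: Trading temperature for field}
By continuity we may assume that all fields are positive, and we may assume $K'\neq0$. Put $w_x=\sum_yK'_{xy}$. For $|t|\le1$ and $z\ge0$ define
\[
f(t,z)=\frac{\log Z(K+tK',h+zw)}{2|K'|},\qquad M=\partial_zf,\qquad U=\partial_tf,\qquad Q=M+U .
\]
Then $M,U\in[0,1]$. The functions $\sigma_x+\sigma_y\pm\sigma_x\sigma_y$ are increasing. In particular $M$ and $Q$ are expectations of increasing functions. Moreover, if $z'-z\ge|t'-t|$, the Gibbs measure at $(t',z')$ has an increasing density with respect to the one at $(t,z)$. So the FKG inequality gives
\begin{equation}\label{eq:cone}
G(0,z-|t|)\le G(t,z)\le G(0,z+|t|)\qquad\text{for }G\in\{M,Q\}\text{ and }z\ge|t| .
\end{equation}

\subsubsection*{Step 2: Choosing a scale}
Suppose that no function $\omega$ tending to zero satisfies \eqref{eq:heat}. Then there are $\varepsilon>0$, numbers $\lambda_n\to0$, and models indexed by $n$, such that
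\begin{equation}\label{eq:jump}
U_n(\lambda_n,0)-U_n(-\lambda_n,0)\ge\varepsilon .
\end{equation}
Divide $[\lambda_n,\sqrt{\lambda_n}]$ into $k_n=\lfloor\sqrt{\log(1/\lambda_n)}\rfloor$ intervals of equal logarithmic length. This length tends to infinity. The functions $M_n(0,\cdot)$ and $Q_n(0,\cdot)$ are nondecreasing, and their sum lies in $[0,3]$. So on one of the intervals both vary by at most $3/k_n$. Let $s_n$ be its geometric midpoint, so that $\lambda_n\le s_n\to0$. Along a subsequence, $M_n(0,s_nz)$ and $Q_n(0,s_nz)$ converge to limits that do not depend on $z>0$. By \eqref{eq:cone}, there are constants $\mu$ and $u$ such that
\begin{equation}\label{eq:flat}
M_n(s_nt,s_nz)\to\mu\quad\text{and}\quad U_n(s_nt,s_nz)\to u\qquad\text{whenever }z>|t| .
\end{equation}

\subsubsection*{Step 3: Analytic continuation}
Fix $t\in\mathbb R$. By \eqref{eq:herglotz}, for large $n$ the function $z\mapsto M_n(s_nt,s_nz)$ is analytic on $\operatorname{Re}z>0$ and has positive real part. It is at most $1$ at $z=1$. These functions are therefore locally uniformly bounded, and Vitali's theorem extends the first limit in \eqref{eq:flat} to all $z>0$.

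Now integrate the gradient of $f_n(s_n\,\cdot\,,s_n\,\cdot\,)$ along the segments joining $(0,0)$, $(0,z)$, $(t,z)$ and $(t,0)$, where $z=|t|+1$. Bounded convergence gives
\[
\frac{f_n(s_nt,0)-f_n(0,0)}{s_n}\to\mu z+ut-\mu z=ut .
\]
The left side is convex in $t$, so its derivatives converge too. Thus $U_n(\pm s_n,0)\to u$. Since $U_n(\cdot,0)$ is nondecreasing and $\lambda_n\le s_n$, this contradicts \eqref{eq:jump} and proves \eqref{eq:heat}.

Finally, \eqref{eq:heat} and convexity give $\log\av{e^{\pm\lambda(\cH'-\av{\cH'})}}\le\lambda\omega(\lambda)|K'|$. The bound \eqref{eq:conc} follows from Jensen's inequality and $e^{|x|}\le e^x+e^{-x}$. \qed

\section{Proof of Theorem \ref{thm:response}}\label{app:response}

\subsection{Random Currents}\label{sec:currents}
We recall what is needed from \cite{Aiz,DC}. Add a ghost vertex $\g$, with $\sigma_\g=1$ and $K_{x\g}=h_x$. A \emph{current} $n$ assigns a nonnegative integer $n_e$ to each pair $e$ in $V\cup\{\g\}$, and we view it as a multigraph. Its weight is $w(n)=\prod_eK_e^{n_e}/n_e!$, and $\partial n$ is its set of vertices of odd degree, called sources. Edges not incident to $\g$ are \emph{internal}, and $|n|$ is their number.

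For $S\subseteq V\cup\{\g\}$ of even size, put $Z^S=\sum_{\partial n=S}w(n)$. Then $Z^\emptyset=Z$ and $Z^S=Z\av{\sigma_S}$. Let $\bP^S$ be the law proportional to $w$ on $\{\partial n=S\}$. We write $xy$ for the source set $\{x\}\triangle\{y\}$. A subscript $V'\subseteq V$ refers to the \emph{induced ferromagnet}, which keeps the couplings and fields of $V'$ and discards the other vertices.

Two facts follow directly from the form of $w$. First, with $(x)_k$ the falling factorial, every current $k$ and function $f\ge0$ satisfy
\begin{equation}\label{eq:insert}
\bE^S\Big[f(n)\prod_e(n_e)_{k_e}\Big]=\frac{\prod_eK_e^{k_e}}{Z^S}\sum_{\partial n=S\triangle\partial k}w(n)f(n+k).
\end{equation}
Second, let $(n_1,n_2)\sim\bP^S\otimes\bP^\emptyset$. Given the multigraph $n_1+n_2$, with parallel edges distinguished, $n_2$ is a uniformly chosen subgraph with all degrees even. Such subgraphs form a group under symmetric difference, and the signs $\varepsilon_e=1-2\cdot\one\{e\in n_2\}$ are characters of this group. Hence
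\begin{equation}\label{eq:char}
\text{a product of signs $\varepsilon_e$ is either identically $1$ or has conditional mean $0$.}
\end{equation}

\subsubsection*{Bridges}
Assume that all fields are positive, and let $\bP_a=\bP^{a\g}\otimes\bP^\emptyset$. A \emph{bridge} is an edge of $n_1+n_2$ that lies on no cycle. By parity, every bridge belongs to $n_1$ and separates $a$ from $\g$. Differentiating $\log Z^{a\g}-\log Z$ with respect to $\log K_{xy}$, and using \eqref{eq:char}, gives
\begin{equation}\label{eq:bridge}
\frac{\Cov(\sigma_a,K_{xy}\sigma_x\sigma_y)}{m_a}=\bE_a[n_{1,xy}-n_{2,xy}]=\bP_a(\text{there is a bridge joining $x$ and $y$}).
\end{equation}
Let $e_1,\dots,e_\tau$ be the internal bridges, in the order in which any path from $a$ to $\g$ crosses them. Then $\Cov(\sigma_a,\cH)=m_a\bE_a\tau$.

Let $A_j$ be the vertex set of the component of $a$ after $e_j$ is deleted, and put $V_j=V\setminus A_j$. Let $a_j$ be the endpoint of $e_j$ in $V_j$. Set $V_0=V$ and $a_0=a$. Let $\cF_j$ record $\min(\tau,j)$ and, for each $i\le\min(\tau,j)$, the set $A_i$ and both currents on the pairs meeting $A_i$. The only edge leaving $A_j$ is $e_j$, and the weights factorize. This gives a Markov property:
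\begin{equation}\label{eq:markov}
\begin{gathered}
\text{on $\{\tau\ge j\}$, given $\cF_j$, the currents on $V_j\cup\{\g\}$ have law $\bP^{a_j\g}_{V_j}\otimes\bP^\emptyset_{V_j}$,}\\
\text{and their internal bridges are $e_{j+1},\dots,e_\tau$.}
\end{gathered}
\end{equation}

\subsection{Counting Bridges}
We must show that $\bE_a\tau\le5/\delta$. The idea is that, in a long sequence of bridges, most bridges of large magnetization lie in a small set that can be predicted in advance. Theorem \ref{thm:heat} shows that such a set contains few bridges.

We use parameters $\lambda\in(0,1]$ and $\ell,D\in\mathbb N$, to be chosen depending only on $\eta$, and we assume $\delta\le1/D$. For $0\le j\le\tau$ put
\[
\mu_j=\av{\sigma_{a_j}}_{V_j}\le m_{a_j},\qquad p_j=\bP^\emptyset_{V_j}(a_j\leftrightarrow\g).
\]
Call $j$ \emph{good} if $\mu_j\ge\eta$.

\subsubsection*{Step 1: Stopping probabilities}
Condition on $\cF_j$, with $\tau\ge j$. If $n_1$ is odd on the pair $a_j\g$, then $\tau=j$. Removing the field at $a_j$ divides $Z_{V_j}$ by at most $e^{h_{a_j}}$. So by \eqref{eq:markov} and \eqref{eq:field}, this event has probability at least
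\[
\frac{e^{-h_{a_j}}\sinh h_{a_j}}{\mu_j}\ge\frac{\min(h_{a_j},1)}{4\mu_j}\ge\frac{\delta\min(\mu_j,\eta)}{4\mu_j}.
\]
We also have $\tau=j$ if $n_2$ connects $a_j$ to $\g$, because $n_1$ provides a second, edge-disjoint path. This has probability $p_j$. Since $\sum_j\bP_a(\tau=j)=1$, we obtain
\begin{equation}\label{eq:stop}
\bE_a\#\{j\le\tau: j\text{ is not good}\}\le\frac4\delta,\qquad \bE_a[\tau+1]\le\frac4{\delta\eta},\qquad \bE_a\sum_{j\le\tau}p_j\le1 .
\end{equation}
It remains to show that the expected number of good indices is at most $1/\delta$.

\subsubsection*{Step 2: A short path}
We claim that $n_1$ contains a self-avoiding path $\gamma$ from $a$ to $\g$ with
\begin{equation}\label{eq:path}
\bE_a\sum_{x\in\gamma\setminus\{\g\}}\min(1,\delta\eta\rho_x)\le2 .
\end{equation}
Start at $x=a$. Give the edges at $x$ independent uniform labels in $[0,1]$, move along the edge with the largest label, and delete that edge. Repeat with fresh labels until $\g$ is reached. The current vertex always has odd degree, so the walk cannot stop elsewhere.

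Consider the first step. The joint density of the largest label $u$, the new vertex $y$ and the remaining current $n$ is proportional to $K_{xy}\,w(n)\,u^{\deg_n(x)}\one\{\partial n=y\g\}$. So, given $(u,y)$, the current $n$ has law $\bP^{y\g}$ for the ferromagnet in which the field and all couplings at $x$ are multiplied by $u$. Given $u$, the vertex $y\in V\cup\{\g\}$ has probability proportional to $K_{xy}$ times the mean of $\sigma_y$ in that ferromagnet.

By induction, the same description holds at every step, with couplings $K_{xy}u_xu_y$ and fields $h_xu_x$ for some $u\in(0,1]^V$. By Griffiths' inequalities and \eqref{eq:field}, each step from $x$ therefore goes to $\g$ with conditional probability at least
\[
\frac{h_x}{h_x+(Km)_x}\ge\frac12\min(1,\delta\eta\rho_x).
\]
The sum of these probabilities over all steps has mean at most $1$. Erasing loops proves the claim.

Divide $\{0,\dots,\tau\}$ into consecutive blocks of $\ell$ indices, the last of which may be shorter. The path $\gamma$ visits $a_0,\dots,a_\tau$ in order. Call a block with indices $j,\dots,k$ \emph{long} if $\sum\rho_x>D$ along the part of $\gamma$ from $a_j$ to $a_k$. These parts are disjoint, and each long one contributes at least $\delta\eta D$ to the sum in \eqref{eq:path}. Hence
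\begin{equation}\label{eq:long}
\bE_a\#\{\text{long blocks}\}\le\frac2{\delta\eta D}.
\end{equation}
The first good index of a block, if there is one, is its \emph{leader}. Whether $j$ is a leader is determined by $\cF_j$. By \eqref{eq:stop},
\begin{equation}\label{eq:leaders}
\bE_a\#\{\text{leaders}\}\le1+\frac4{\delta\eta\ell}.
\end{equation}

\subsubsection*{Step 3: Predicted vertices carry few bridges}
For a leader $j$ and $y\in V_j$, write
\[
\av{\sigma_{a_j}\sigma_y}_{V_j}=Z_{V_j}^{a_jy}/Z_{V_j}=T_j(y)+U_j(y),
\]
where $T_j(y)$ is the contribution of the currents that do not connect $a_j$ to $\g$, and $U_j(y)$ that of the others. Define the $\cF_j$-measurable sets
\[
W_j=\{y\in V_j: m_y\ge\eta,\ T_j(y)\ge\eta^2/2\},\qquad W_j'=W_j\setminus\bigcup_{\text{leaders }i<j}W_i,
\]
and let $W$ be the union of the $W_j$ over all leaders.

Let $\mathcal X_y$ be the event that the component of $a$ in the internal edges of $n_1$ is joined to $\g$ by exactly one edge of $n_1$, and that this edge is at $y$. These events are disjoint. By parity, $n_1$ connects $a$ to $a_j$, and no edge joins $A_j$ to $\g$. So \eqref{eq:markov} gives, on deleting the edge $y\g$,
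\[
\bP_a(\mathcal X_y\mid\cF_j)=h_yT_j(y)/\mu_j\ge h_y\eta^2/2\qquad\text{for }y\in W_j .
\]
Decomposing according to the leader $j$ with $y\in W_j'$ yields $\bP_a(\mathcal X_y)\ge\frac12h_y\eta^2\,\bP_a(y\in W)$. By \eqref{eq:field}, $h_y\ge\delta\eta\rho_y$ on $W$. Summing over $y$ gives
\[
\bE_a\sum_{y\in W}\rho_y\le\frac2{\delta\eta^3}.
\]

Call an index $k$ \emph{predicted} if $a_k\in W_j$ for some leader $j<k$. In that case $e_k$ has an endpoint in $W'_j$ for some leader $j<k$. Fix a leader $j$ and condition on $\cF_j$. In the induced ferromagnet on $V_j$, let $K'$ consist of the couplings that have an endpoint in $W_j'$. By \eqref{eq:markov}, \eqref{eq:bridge} and \eqref{eq:conc}, the expected number of later internal bridges with an endpoint in $W'_j$ is
\[
\frac{\Cov_{V_j}(\sigma_{a_j},\cH')}{\mu_j}\le\frac1\eta\Big(\omega(\lambda)\sum_{y\in W_j'}\rho_y+\frac1\lambda\Big).
\]
The sets $W'_j$ are disjoint. Summing over leaders, we get
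\begin{equation}\label{eq:pred}
\bE_a\#\{\text{predicted indices}\}\le\frac{2\omega(\lambda)}{\delta\eta^4}+\frac1{\eta\lambda}\Big(1+\frac4{\delta\eta\ell}\Big).
\end{equation}

\subsubsection*{Step 4: Most good indices are predicted}
For a leader $j$, let $\Pi_j$ be the set of self-avoiding paths $\pi$ in $V_j$ that start at $a_j$ and satisfy $\sum_{x\in\pi}\rho_x\le D$. Write $y_\pi$ for the last vertex of $\pi$, and put $K(\pi)=\prod_{e\in\pi}K_e$ and $Y(n)=\sum_{\pi\in\Pi_j}\prod_{e\in\pi}n_e$.

By \eqref{eq:insert}, factorial moments under $\bP^\emptyset_{V_j}$ are at most those of independent Poisson variables with means $K_e$. A path in $\Pi_j$ has at most $D$ vertices, each with row sum at most $D$. Therefore
\[
\bE^\emptyset_{V_j}Y^2\le\sum_{\pi\in\Pi_j}K(\pi)\sum_{\pi'\in\Pi_j}\prod_{e\in\pi'}\big(K_e+\one\{e\in\pi\}\big)\le C_D^2,\qquad C_D=D(D+2)^D .
\]
Adding the path $\pi$ to a current preserves the event $a_j\leftrightarrow\g$. So \eqref{eq:insert} and the Cauchy--Schwarz inequality give
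\[
\sum_{\pi\in\Pi_j}K(\pi)U_j(y_\pi)\le\bE^\emptyset_{V_j}\big[Y\one\{a_j\leftrightarrow\g\}\big]\le C_D\sqrt{p_j}.
\]

Say that the leader $j$ \emph{fails} if $n_1$ contains some $\pi\in\Pi_j$ with $U_j(y_\pi)>\eta^2/2$. By \eqref{eq:markov} and \eqref{eq:insert}, $\bP_a(\pi\subseteq n_1\mid\cF_j)\le K(\pi)/\mu_j\le K(\pi)/\eta$. Thus $j$ fails with conditional probability at most $2C_D\eta^{-3}\sqrt{p_j}$. By \eqref{eq:stop} and the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:fail}
\bE_a\#\{\text{leaders that fail}\}\le\frac{4C_D}{\eta^3\sqrt{\delta\eta}} .
\end{equation}

Consider a block that is not long and whose leader $j$ does not fail. Let $k>j$ be a good index in it. The part of $\gamma$ from $a_j$ to $a_k$ belongs to $\Pi_j$, so $U_j(a_k)\le\eta^2/2$. By Griffiths' inequalities,
\[
\av{\sigma_{a_j}\sigma_{a_k}}_{V_j}\ge\mu_j\av{\sigma_{a_k}}_{V_j}\ge\mu_j\mu_k\ge\eta^2\qquad\text{and}\qquad m_{a_k}\ge\mu_k\ge\eta .
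\]
Hence $a_k\in W_j$, and $k$ is predicted.

\subsubsection*{Step 5: Choice of parameters}
Every good index is a leader, or is predicted, or lies in a long block, or lies in a block whose leader fails. By \eqref{eq:long}--\eqref{eq:fail},
\[
\delta\,\bE_a\#\{\text{good indices}\}\le\frac{2\omega(\lambda)}{\eta^4}+\Big(\delta+\frac4{\eta\ell}\Big)\Big(1+\frac1{\eta\lambda}\Big)+\frac{2\ell}{\eta D}+\frac{4\ell C_D\sqrt\delta}{\eta^{7/2}} .
\]
Choose $\lambda$ small, then $\ell$ large, then $D$ large, and finally $\delta_0$ small, so that the right side is at most $1$ for $\delta\le\delta_0$. Together with \eqref{eq:stop}, this gives $\bE_a\tau\le5/\delta$. \qed

\section{Proof of Theorem \ref{thm:clt}}\label{app:clt}

\subsection{Series Classes}
Let $(n_1,n_2)\sim\bP^\emptyset\otimes\bP^\emptyset$. All degrees of $n_1+n_2$ are even, so every edge lies on a cycle. Two edges are \emph{in series} if they lie on the same cycles, or equivalently if their characters $\varepsilon_e$ coincide. For an equivalence class $\mathcal S$, let $|\mathcal S|$ be its number of internal edges and $\varepsilon_{\mathcal S}$ its character. Define
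\[
\cQ(K,h)=\bE\sum_{\mathcal S}|\mathcal S|^4 .
\]

\begin{lemma}\label{lem:second}
For a ferromagnet $(K,h)$, let $F(s)=\log Z(e^sK,h)$. Then, for all real $s$ and $t$,
\[
F(s+t)+F(s-t)-2F(s)-t^2F''(s)\ge-\frac{t^4}{12}\,\cQ(e^sK,h).
\]
\end{lemma}

\begin{proof}
Work in the ferromagnet $(e^sK,h)$, and assume $t\ge0$. The logarithm of the moment generating function of $|n_1|$ is $F(s+t)-F(s)$. Put $\Xi=|n_1|-|n_2|=\sum_{\mathcal S}|\mathcal S|\varepsilon_{\mathcal S}$. By \eqref{eq:char}, $2F''(s)=\bE\,\Xi^2=\bE\sum_{\mathcal S}|\mathcal S|^2$. Also by \eqref{eq:char}, every term in the expansion of
\[
e^{t\Xi}=\prod_{\mathcal S}\big(\cosh(t|\mathcal S|)+\varepsilon_{\mathcal S}\sinh(t|\mathcal S|)\big)
\]
has nonnegative mean given $n_1+n_2$. Keep the term without signs and apply Jensen's inequality:
\[
F(s+t)+F(s-t)-2F(s)=\log\bE e^{t\Xi}\ge\bE\sum_{\mathcal S}\log\cosh(t|\mathcal S|).
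\]
Now use $\log\cosh x\ge x^2/2-x^4/12$.
\end{proof}

Write $X_x=\sum_{y\in V}K_{xy}\sigma_y$ for the local field at $x$.

\begin{lemma}\label{lem:fourth}
Let $\delta>0$, $\bar\tau\ge1$, and let $v$ be a positive vector with $\av{X_x^2}\le v_x^2$ and $h_x\ge\delta v_x$ for all $x$. Suppose that $\bE_a\tau\le\bar\tau$ in every induced ferromagnet and for every starting vertex $a$. Then, with an absolute constant $C$,
\[
\cQ(K,h)\le C\Big(\av\cH+\frac{\bar\tau}\delta\sum_av_a\Cov(\sigma_a,\cH)\Big).
\]
\end{lemma}

\begin{proof}
Let $\mathcal S$ be a class with $|\mathcal S|=k$, and fix a cycle containing it. Two distinct internal edges $e,f\in\mathcal S$ divide this cycle into two arcs. Let $q(e,f)$ be the smaller of the numbers of internal edges of $\mathcal S$ on the two arcs. The sum of $q(e,f)^2$ over ordered pairs is $k\sum_{i=0}^{k-2}\min(i,k-2-i)^2$, which is at least $ck^4$ for $k\ge4$. Since $\bE\sum_{\mathcal S}|\mathcal S|=2\av\cH$, we have
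\[
\cQ(K,h)\le C\big(\av\cH+\Sigma\big),\qquad \Sigma=\bE\sum_{e,f}q(e,f)^2,
\]
where the sum is over ordered pairs of distinct internal edges in series.

Take such a pair with $q(e,f)\ge1$, and delete $e$ and $f$. The two arcs now lie in different components, since otherwise some cycle would contain $e$ but not $f$. At least one of these components avoids $\g$. Call its vertex set $A$. Write $e=ab$ and $f=cd$, with $a,c\in A$ and $b,d\in V\setminus A$. These four vertices are distinct. The edges $e$ and $f$ are the only ones leaving $A$, so by parity they belong to the same current. Every other edge of $\mathcal S$ in this component is a cut edge of it, because each cycle through such an edge contains $e$.

For $a\ne c$ in $A$, consider the pairs $(k_1,k_2)$ of currents on the pairs within $A$ such that $\partial k_1=\{a,c\}$, $\partial k_2=\emptyset$, and $k_1+k_2$ connects $A$. Let $\Omega_A(a,c)$ be the sum, over these pairs, of $w(k_1)w(k_2)$ times the squared number of cut edges of $k_1+k_2$. Factorizing the weights across the boundary of $A$ gives
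\[
\Sigma\le2\sum_{a\ne c}\ \sum_{A\ni a,c}\Omega_A(a,c)\frac{Z_{V\setminus A}^2}{Z^2}\sum_{b,d\in V\setminus A}K_{ab}K_{cd}\av{\sigma_b\sigma_d}_{V\setminus A}.
\]
By Griffiths' inequalities and the Cauchy--Schwarz inequality, the inner sum is at most $\av{X_aX_c}\le v_av_c\le v_ah_c/\delta$. The same factorization, with $c\g$ as the only edge leaving $A$, shows that
\[
h_c\sum_{A\ni a,c}\Omega_A(a,c)\frac{Z_{V\setminus A}^2}{Z^2}=m_a\,\bE_a\big[\tau^2\one\{\text{there is a bridge joining $c$ and $\g$}\}\big].
\]
At most one bridge is incident to $\g$. Hence $\Sigma\le2\delta^{-1}\sum_av_am_a\bE_a\tau^2$. Finally, $\tau^2=\tau+2\sum_{j=1}^\tau(\tau-j)$, so \eqref{eq:markov} gives $\bE_a\tau^2\le3\bar\tau\,\bE_a\tau$. Since $m_a\bE_a\tau=\Cov(\sigma_a,\cH)$, the lemma follows.
\end{proof}

\subsection{An Auxiliary Field}
From now on Assumption \ref{ass} is in force. We delete the vertices with $r_i=0$, which changes neither $H_N$ nor $\psi_N$. We need a field that satisfies \eqref{eq:field} and changes the log-partition function very little. For bounded degree graphs a constant field would do. In general the field must be adapted to the model.

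\begin{lemma}\label{lem:field}
Fix $b\in\Theta$. There is a constant $C$ for which the following holds for all large $N$. Let $L\ge1$ and $\eta=e^{-L^2}$, and let $\delta>0$ be smaller than a threshold depending on $L$ but not on $N$. Then there is a positive field $h$ such that, in the ferromagnet $(bJ_N,h)$ and with $v_x=m_x+\av{X_x^2}^{1/2}$,
\begin{equation}\label{eq:fixed}
h_x=\delta\rho_x\big(v_x+L\min(m_x,\eta)\big),\qquad \|v\|^2\le Ca_N,\qquad h\cdot m\le C\delta a_N .
\end{equation}
\end{lemma}

\begin{proof}
Put $K=bJ_N$ and $\delta'=(1+L)\delta$, and fix $\kappa>0$ with $(1+2\kappa)b\in\Theta$. No constant below depends on $L$, $\delta$ or $N$. For any field $h\ge0$ we have $m_x\le v_x\le\rho_x$ and $v_x>0$. So the right side of the equation in \eqref{eq:fixed} maps the box $\prod_x[0,\delta'\rho_x^2]$ continuously into itself. Let $h$ be a fixed point, given by Brouwer's theorem. Then $0<h_x\le\delta'\rho_xv_x$.

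\emph{The bound on $v$.} Call $x$ light if $r_x\le r$, and heavy otherwise. By Assumption \ref{ass}(2), $\sum_{x\text{ heavy}}\rho_x^2\le Ca_N$. Put $Y_x=X_x+h_x$. For light $x$ and small $\delta'$, the variable $Y_x$ is bounded by a constant, and so
\[
\av{\sigma_xY_x}=\av{Y_x\tanh Y_x}\ge c\av{Y_x^2}\ge cv_x^2/4 .
\]
The last step uses $m_x=\av{\tanh Y_x}$ and $\av{X_x}\ge0$. Thus $\|v\|^2\le C(a_N+G)$, where $G=\av\cH+h\cdot m$.

The function $\log Z$ is jointly convex in the couplings and fields, and is nonnegative. Therefore
\[
\kappa G\le\log Z\big((1+\kappa)K,(1+\kappa)h\big)\le\psi_N((1+2\kappa)b)+\sum_x\log\cosh(Ch_x).
\]
Bound $\log\cosh u$ by $u^2$ at light vertices and by $u$ at heavy ones. This gives $G\le Ca_N+C\delta'^2\|v\|^2$. For small $\delta'$ we conclude that $\|v\|^2\le Ca_N$. It follows that $\sum_x\rho_x^2m_x^2\le Ca_N$. For $u\in(0,1]$, let $f_u$ be the vector with entries $\min(m_x,u)$. By the Cauchy--Schwarz inequality,
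\begin{equation}\label{eq:cost}
h\cdot m\le C\delta\sqrt{a_N}\big(\sqrt{a_N}+L\|f_\eta\|\big)\le C\delta'a_N .
\end{equation}

\emph{Small magnetizations contribute little.} Under $\bP^{x\g}$ the degree of $x$ is at least $1$. By \eqref{eq:insert}, its mean is $((Km)_x+h_x)/m_x$. Hence $m\le Km+h$, and
\[
\|f_u\|^2\le f_u\cdot m\le f_u^\top Kf_u+u\sum_x\rho_x(m_x-u)_++h\cdot m .
\]
Choose $c\in(0,1)$ such that $\mathcal I(x)\le(1+\kappa)x^2/2$ on $[0,c]$. Apply \eqref{eq:var} at $\beta=(1+2\kappa)b$ with $g=cf_u/u$, to get
\[
f_u^\top Kf_u\le\frac{1+\kappa}{1+2\kappa}\|f_u\|^2+Cu^2a_N .
\]
The last three displays show that, for $u\in[\eta,1]$,
\[
\|f_\eta\|^2\le\|f_u\|^2\le C\Big(u^2a_N+u\sum_x\rho_x(m_x-u)_++\delta'a_N\Big).
\]
Average over $u\in[\eta,1]$ with respect to $du/u$, which has total mass $L^2$. Since $\int_0^1(m_x-u)_+\,du=m_x^2/2$, we obtain $\|f_\eta\|^2\le Ca_N(L^{-2}+\delta')$. If $\delta'\le L^{-2}$, the first inequality in \eqref{eq:cost} now gives $h\cdot m\le C\delta a_N$.
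\end{proof}

\begin{lemma}\label{lem:info}
$I_N(\beta)\gtrsim a_N$, uniformly on compact subsets of $\Theta$.
\end{lemma}

\begin{proof}
Work in the ferromagnet $(\beta J_N,0)$, where $2\cH=\sum_x\sigma_xX_x$. Apply Griffiths' inequalities, and then condition on the spins other than $\sigma_x$:
\[
2\beta^2I_N(\beta)=\sum_x\Cov(\sigma_xX_x,\cH)\ge\sum_x\Var(\sigma_xX_x)\ge\sum_x\sech^2(\beta r_x)\av{X_x^2}.
\]
Now $\av{X_x^2}\ge\av{X_x\tanh X_x}=\av{\sigma_xX_x}$, and $\sum_x\av{\sigma_xX_x}=2\beta\psi_N'(\beta)\ge2\psi_N(\beta)\ge ca_N$. For $M\ge r$, the vertices with $r_x>M$ contribute at most $\beta\sum_xr_x\one\{r_x>M\}\le Ca_N/M$ to the last sum. Take $M$ large.
\end{proof}

\subsection{Completing the Proof}
Fix a compact interval $S$ with $e^S\subset\Theta$, and $b\in\Theta$ with $\log b>\max S$.

\subsubsection*{Step 1: Adding the field}
Fix $L\ge1$ and let $N$ be large. Take $h$ and $v$ from Lemma \ref{lem:field}, with $\delta=L^{-1/3}a_N^{-1/2}$. For $s\le\log b$, let $m(s)$ be the magnetization vector of $(e^sJ_N,h)$, and put
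\[
F_N(s)=\log Z(e^sJ_N,h),\qquad \Gamma_N(s)=F_N(s)-\psi_N(e^s),\qquad \cQ_N(s)=\cQ(e^sJ_N,h).
\]
By Griffiths' inequalities, $\Gamma_N$ is nondecreasing and
\[
0\le\Gamma_N(s)\le h\cdot m(\log b)\le CL^{-1/3}\sqrt{a_N}.
\]
In particular $0\le F_N\le Ca_N$.

At $s=\log b$ we have $(Km)_x\le v_x$, and $L\eta\le1$. So \eqref{eq:fixed} implies \eqref{eq:field}, with $L\delta$ in place of $\delta$. By Griffiths' inequalities, this condition and the bound $\av{X_x^2}\le v_x^2$ persist for all $s\le\log b$ and in all induced ferromagnets. For large $N$ we have $L\delta\le\delta_0(\eta)$. Theorem \ref{thm:response} then allows us to apply Lemma \ref{lem:fourth} with $\bar\tau=5/(L\delta)$. Since $\av\cH=F_N'(s)$ and $\Cov(\sigma_a,\cH)=m_a'(s)$, integration gives
\[
\int_{-\infty}^{\log b}\cQ_N(s)\,ds\le C\Big(a_N+\frac{v\cdot m(\log b)}{L\delta^2}\Big)\le C\big(a_N+L^{-1/3}a_N^2\big).
\]
The constants do not depend on $L$. Letting $L=L_N\to\infty$ slowly enough, we obtain fields for which
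\begin{equation}\label{eq:two}
\Gamma_N(\log b)=o(\sqrt{a_N})\qquad\text{and}\qquad\int_{-\infty}^{\log b}\cQ_N(s)\,ds=o(a_N^2).
\end{equation}

\subsubsection*{Step 2: Averaging over the temperature}
Fix $\theta>0$, put $t=\theta/\sqrt{a_N}$, and let
\[
D_{N,\theta}(s)=F_N(s+t)+F_N(s-t)-2F_N(s)-t^2F_N''(s).
\]
Let $\chi\ge0$ be smooth, compactly supported in $(-\infty,\log b)$, and equal to $1$ on $S$. Moving the differences and derivatives onto $\chi$ gives
\[
\int\chi D_{N,\theta}\,ds=\int F_N(s)\big(\chi(s+t)+\chi(s-t)-2\chi(s)-t^2\chi''(s)\big)\,ds=O(a_Nt^4)=o(1).
\]
By Lemma \ref{lem:second} and \eqref{eq:two}, the negative part of $\chi D_{N,\theta}$ has integral $o(1)$. Hence so does the positive part, and $\int_S|D_{N,\theta}|\,ds\to0$. Since $\Gamma_N$ is nondecreasing and nonnegative, \eqref{eq:two} also gives
\[
\int_S\big(\Gamma_N(s+t)-\Gamma_N(s-t)\big)\,ds\le2t\,\Gamma_N(\log b)\to0 .
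\]
Finally, $F_N$ is convex and $0\le F_N\le Ca_N$, so $\int_SF_N''\,ds\le Ca_N$.

Fix $M>0$. Markov's inequality and a diagonal argument yield sets $S_N\subseteq S$ with $\Leb(S\setminus S_N)\le C/M+o(1)$ and the following properties. We have $F_N''\le Ma_N$ on $S_N$. For every rational $\theta>0$, both $D_{N,\theta}(s)$ and $\Gamma_N(s+t)-\Gamma_N(s-t)$ tend to zero uniformly in $s\in S_N$.

\subsubsection*{Step 3: Identifying the limit}
Let $s_N\in S_N$ and $\beta_N=e^{s_N}$. Pass to a subsequence along which $\beta_N\to\beta$, $F_N''(s_N)/a_N\to\nu$ and $\psi_N'(\beta_N)/a_N\to u$. All three sequences are bounded. In the ferromagnet $(\beta_NJ_N,h)$, let $n\sim\bP^\emptyset$ and $\xi_N=(|n|-F_N'(s_N))/\sqrt{a_N}$. Then
\[
\phi_N(\theta):=\log\bE e^{\theta\xi_N}=F_N\big(s_N+\theta/\sqrt{a_N}\big)-F_N(s_N)-\theta F_N'(s_N)/\sqrt{a_N}\ \ge0 .
\]
By Step 2, $\phi_N(\theta)+\phi_N(-\theta)\to\nu\theta^2$ for rational $\theta$. So all exponential moments of $\xi_N$ are bounded. Any subsequential limit $\xi$ is centered, and $\xi-\xi'\sim\cN(0,2\nu)$ for an independent copy $\xi'$. Cram\'er's theorem \cite{Cra} states that independent summands of a normal variable are normal, possibly degenerate. Thus $\xi\sim\cN(0,\nu)$, and $\phi_N(\theta)\to\nu\theta^2/2$ for all real $\theta$.

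The increments of $\Gamma_N$ vanish by Step 2, so we can remove the field:
\[
\psi_N\big(\beta_Ne^{\theta/\sqrt{a_N}}\big)-\psi_N(\beta_N)-\theta F_N'(s_N)/\sqrt{a_N}\to\nu\theta^2/2 .
\]
The left side is convex in $\theta$. So the convergence is locally uniform, and the derivatives at $\theta=0$ tend to zero. The latter fact allows us to replace $F_N'(s_N)$ by $\beta_N\psi_N'(\beta_N)$. For fixed $x\in\mathbb R$, substitute
\[
\theta=\sqrt{a_N}\log\Big(1+\frac x{\beta_N\sqrt{a_N}}\Big)=\frac x{\beta_N}-\frac{x^2}{2\beta_N^2\sqrt{a_N}}+O(a_N^{-1}).
\]
With $\iota=\nu/\beta^2-u/\beta$, the result is
\[
\psi_N\big(\beta_N+x/\sqrt{a_N}\big)-\psi_N(\beta_N)-x\psi_N'(\beta_N)/\sqrt{a_N}\to\iota x^2/2 .
\]
The left side is the logarithm of the moment generating function of $(H_N-\E_{\beta_N}H_N)/\sqrt{a_N}$. Hence $I_N(\beta_N)/a_N\to\iota$, and $\iota>0$ by Lemma \ref{lem:info}. Put $\Lambda_{N,\beta}(t)=\log\E_\beta e^{t\Delta_N(\beta)}$. We have shown that $\Lambda_{N,\beta_N}(t)\to t^2/2$ locally uniformly in $t$. The limit does not depend on the subsequence, so this holds along the whole sequence.

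\subsubsection*{Step 4: The exceptional sets}
The points $s_N\in S_N$, the number $M$ and the interval $S$ were arbitrary. Thus, for each $k$, the function $\beta\mapsto\sup_{|t|\le k}|\Lambda_{N,\beta}(t)-t^2/2|$ tends to zero in Lebesgue measure on compact subsets of $\Theta$. Let $\Theta^{(k)}$ be compact intervals whose interiors increase to $\Theta$, and define
\[
\cE_N=\Big\{\beta\in\Theta^{(k_N)}:\ \sup_{|t|\le k_N}\big|\Lambda_{N,\beta}(t)-t^2/2\big|>1/k_N\Big\}.
\]
If $k_N\to\infty$ slowly enough, then $\Leb(\cE_N)\to0$, and these sets have the required property. \qed

\section{Proofs from Sections \ref{sec:est} and \ref{sec:lan}}\label{app:stat}

\subsection{Proofs of Theorems \ref{thm:mle} and \ref{thm:lan}}
Let $\beta_N$ be regular, and write $\Delta_N=\Delta_N(\beta_N)$ and $\Lambda_N=\Lambda_{N,\beta_N}$. By Theorem \ref{thm:clt}, $\Lambda_N(t)\to t^2/2$ for all $t$. Moment generating functions that converge on $\mathbb R$ converge locally uniformly with all their derivatives. Hence $\Lambda_N'(t)\to t$ and $\Lambda_N''(t)\to1$ locally uniformly. From \eqref{eq:model},
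\begin{equation}\label{eq:llr}
\ell_N(\beta_{N,t})-\ell_N(\beta_N)=t\Delta_N-\Lambda_N(t).
\end{equation}
Under $\P_{\beta_{N,t}}$, the logarithm of the moment generating function of $\Delta_N$ at $u$ is $\Lambda_N(t+u)-\Lambda_N(t)$, which tends to $tu+u^2/2$. This proves Theorem \ref{thm:lan}(1).

In particular $\Delta_N$ is tight under each $\P_{\beta_{N,t}}$. The concave function \eqref{eq:llr} is close to $t\Delta_N-t^2/2$ on compact sets. So its maximizer $\hat t_N=\sqrt{I_N(\beta_N)}\,(\hat\beta_N-\beta_N)$ satisfies
\begin{equation}\label{eq:linear}
\hat t_N=\Delta_N+o_P(1)\qquad\text{under each }\P_{\beta_{N,t}},
\end{equation}
and so does any point at which it is within $o_P(1)$ of its maximum. Also $I_N(\hat\beta_N)/I_N(\beta_N)=\Lambda_N''(\hat t_N)\to1$ in probability. This proves Theorem \ref{thm:mle}. By \eqref{eq:llr} and \eqref{eq:linear}, $2(\ell_N(\hat\beta_N)-\ell_N(\beta_N))=\Delta_N^2+o_P(1)$, which proves Theorem \ref{thm:lan}(2). \qed

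\subsection{Proof of Theorem \ref{thm:minimax}}
The H\'ajek--Le Cam theorem \cite[Theorem 3.11.5]{VW} gives the stated lower bound in any locally asymptotically normal sequence of experiments with unit information. It applies by Theorem \ref{thm:lan}(1). By \eqref{eq:linear}, $\hat t_N-t\xrightarrow{D}\cN(0,1)$ under $\P_{\beta_{N,t}}$, which settles the case of bounded loss.

For squared loss, let $u>0$ and $\beta,\beta+u\in\Theta_1$. Chernoff's bound and Lemma \ref{lem:info} give
\[
\P_\beta(\hat\beta_N\ge\beta+u)=\P_\beta\big(H_N\ge\psi_N'(\beta+u)\big)\le\exp\Big(-\int_0^uxI_N(\beta+x)\,dx\Big)\le e^{-ca_Nu^2}.
\]
The lower tail is bounded in the same way. If $I_N(\beta_N)\lesssim a_N$, the rescaled squared error of the projected estimate is therefore uniformly integrable. \qed

\subsection{Proof of Proposition \ref{ppn:sharp}}
(1) Let $N=3n$, and let $c_n$ be $1$ plus the fractional part of $\log n$. Take the disjoint union of $n$ edges of weight $1$ and a complete graph on $n$ vertices with weights $1/(nc_n)$. Assumption \ref{ass} holds with $a_N=N$. For each $\beta\in[1,2]$ there is a subsequence along which $\beta/c_n=1+O(1/n)$. Along it, $n^{-3/4}$ times the total spin of the complete graph converges to a variable $Y$ with density proportional to $e^{-y^4/12}$. This is proved in \cite{EN} for $\beta/c_n=1$, and the perturbation has a bounded likelihood ratio that tends to $1$ in probability. After centering, $H_N/\sqrt n$ thus converges to the sum of $Y^2/(2\beta)$ and an independent normal variable. By Cram\'er's theorem this sum is not normal. By the convergence of types theorem, $\Delta_N(\beta)$ cannot converge to $\cN(0,1)$.

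(2) Consider the three-state Potts model on the complete graph with $n$ vertices and weights $1/n$. At its transition point $\beta_c$, the ordered and disordered phases both have positive limiting probability \cite{EW}. So the Hamiltonian divided by $n$ converges to a nondegenerate two-point law. At inverse temperature $\beta_c+O(1/n)$ the likelihood ratio is bounded above and below, so the same is true along subsequences.

Let $N=n^2$, and take $n$ disjoint complete graphs on $n$ vertices, the $k$th with weights $\beta_c/(n+k)$. For every $\beta\in[1,2]$, one of them is within $O(1/n)$ of its transition point. Suppose that sets $\cE_N$ as in Theorem \ref{thm:clt} existed. Since $\int_1^2I_N(\beta)\,d\beta\le|J_N|\lesssim n^2$, we could choose $\beta_N\in[1,2]\setminus\cE_N$ with $I_N(\beta_N)\lesssim n^2$. Along a subsequence, $(H_N-\E_{\beta_N}H_N)/n$ would then converge to a normal law that has a nondegenerate two-point law as an independent summand. This contradicts Cram\'er's theorem. \qed

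\end{document}
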